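\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,indentfirst,cite}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\DeclareMathOperator{\divv}{div}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\tF}{\tilde F}
\newcommand{\tb}{\tilde b}

\title{Non-uniqueness for compressible non-isothermal flows\\ with small energy and vacuum at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the unforced Cauchy problem in $\mathbb R^3$ for the compressible non-isothermal nematic liquid crystal system, and for the full compressible Navier--Stokes system which it contains. For every adiabatic exponent, under Stokes' relation and for small heat conductivity, we construct data of arbitrarily small mass and energy from which two different solutions emanate. Both are strong solutions at positive times, attain the data strongly, and obey the local conservation laws of mass, momentum and energy. The initial velocity and temperature are bounded and continuous. The initial density is singular at one point and belongs to $L^q$ for any prescribed $q<3$. The proof realizes inside the viscous gas an infinite self-similar chain of elastic collisions, which can take place in two different orders.
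\end{abstract}

\section{Introduction and main results}

A compressible, heat-conducting nematic liquid crystal is described by the simplified Ericksen--Leslie system (see \cite{DL,LZ})
\begin{align}\label{a1}
\begin{cases}
\rho_t+\divv(\rho u)=0,\\
\rho\dot u-\mu\Delta u-(\lambda+\mu)\nabla\divv u+\nabla p=-\nabla d\cdot\Delta d,\\
c_v\rho\dot\theta+p\divv u-\kappa\Delta\theta=Q+|\Delta d+|\nabla d|^2d|^2,\\
\dot d=\Delta d+|\nabla d|^2d,\qquad |d|=1.
\end{cases}
\end{align}
Here $\rho,u,\theta,d$ are the density, velocity, temperature and director, the dot stands for $\partial_t+u\cdot\nabla$, and
\[
p=R\rho\theta,\qquad Q=\lambda(\divv u)^2+\tfrac\mu2|\nabla u+(\nabla u)^{tr}|^2 .
\]
The constants satisfy $R,c_v,\kappa,\mu>0$ and $2\mu+3\lambda\ge0$, and $\gamma\triangleq1+R/c_v$ is the adiabatic exponent. Given a unit vector $\mathbf 1$, we impose
\begin{align}\label{a2}
(\rho,u,\theta,d)|_{t=0}=(\rho_0,u_0,\theta_0,d_0),\qquad
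(\rho,u,\theta,d)\to(0,0,0,\mathbf 1)\ \text{ as }|x|\to\infty .
\end{align}
For $d\equiv\mathbf 1$, \eqref{a1} is the full compressible Navier--Stokes system of an ideal gas.

Local well-posedness with vacuum is due to Cho and Kim \cite{CK} for the gas and to Fan, Li and Nakamura \cite{FLN} for the liquid crystal. Global solutions for the gas were obtained under various smallness conditions in \cite{HL18,WZ,L20}. Liu and Zhong \cite{LZ} treated \eqref{a1}--\eqref{a2} when the energy
\[
\mathbb E_0\triangleq\int_{\mathbb R^3}\Big(\frac12\rho_0|u_0|^2+c_v\rho_0\theta_0+\frac12|\nabla d_0|^2\Big)dx
\]
lies below a threshold that depends on higher norms of the data. Scaling-invariant conditions were later found by Li and Tao \cite{LT} and by Xu and Zhong \cite{XZ}. Behind these works lies the question of whether the problem is well posed for data controlled by the physical quantities alone. As for regularity, smooth solutions can implode, as shown in \cite{MRRS} for barotropic gases and very recently by Gu and Huang \cite{GH} for heat-conducting ones.

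This paper concerns uniqueness. The positive results, such as \cite{H06,FN}, need a reference solution which has some regularity up to the initial time. For incompressible flow, Jia and \v Sver\'ak \cite{JS} proposed that uniqueness fails for large scale-invariant data, even among solutions that are smooth for $t>0$. This was proved with an external force in \cite{ABC}, and a computer-assisted proof without force was announced in \cite{HWY}. Coiculescu and Palasek \cite{CP} obtained non-uniqueness from critical data of infinite energy. For compressible flow, Hoff and Serre \cite{HS} showed that continuous dependence can fail in one dimension in the presence of vacuum, convex integration applies to the hypo-viscous equations \cite{LQZZ}, and forward self-similar solutions were constructed in \cite{GI}. To the best of our knowledge, there has been no example of two solutions of the unforced compressible Navier--Stokes equations that are strong for $t>0$ and have the same finite-energy data. We give one.

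We write $L^q$, $W^{k,q}$ and $H^k$ for the usual spaces on $\mathbb R^3$, and set $D^{k,q}=\{f:\nabla^kf\in L^q\}$, $D^k=D^{k,2}$, $D^1_0=D^1\cap L^6$. A solution with $d\equiv\mathbf1$ and $\rho,\theta\ge0$ is called \emph{strong} on a compact interval $I$ if
\begin{align}\label{strong}
\begin{cases}
\rho\in C(I;L^1\cap H^1\cap W^{1,6}),\quad (u,\theta)\in C(I;D_0^1\cap D^2)\cap L^2(I;D^{2,6}),\\
(u_t,\theta_t)\in L^2(I;D^1_0),\quad(\sqrt\rho u_t,\sqrt\rho\theta_t)\in L^\infty(I;L^2).
\end{cases}
\end{align}

\begin{theorem}\label{thm1}
For every $\gamma>1$ and $q\in(1,3)$ there is $\kappa_0=\kappa_0(\gamma,q)>0$ with the following property. Assume that
\begin{align}\label{coef}
2\mu+3\lambda=0,\qquad 0<\kappa\le\kappa_0R\mu .
\end{align}
Then for every $\ve_0>0$ there are spherically symmetric data $(\rho_0,u_0,\theta_0)$, with $d_0=\mathbf1$, and $T>0$ such that:

\noindent{\rm(i)} The data are smooth and $\rho_0,\theta_0>0$ on $\mathbb R^3\setminus\{0\}$. The functions $u_0,\theta_0$ are continuous on $\mathbb R^3$, $|x|\rho_0u_0$ is bounded, and
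\begin{align}\label{small}
\mathbb E_0+\|\rho_0\|_{L^1\cap L^q}+\|(u_0,\theta_0)\|_{L^\infty}+\|\nabla u_0\|_{L^2}\le\ve_0 .
\end{align}
{\rm(ii)} The problem \eqref{a1}--\eqref{a2} has two solutions $(\rho^\sigma,u^\sigma,\theta^\sigma,\mathbf1)$, $\sigma=0,1$. Each is strong on $[t_*,T]$ for every $t_*\in(0,T)$, and satisfies
\begin{align}\label{class}
\begin{cases}
\rho\in C([0,T];L^1\cap L^q),\quad(\rho u,\rho|u|^2,\rho\theta)\in C([0,T];L^1),\\
u\in L^\infty(0,T;L^\infty\cap D^1_0),\quad(\nabla\theta,\sqrt\rho\dot u)\in L^2(0,T;L^2),
\end{cases}
\end{align}
where the quantities in the first line take at $t=0$ the values given by the data.

\noindent{\rm(iii)} $\rho^0(\cdot,t)\ne\rho^1(\cdot,t)$ for a sequence of times $t\downarrow0$.
\end{theorem}

\begin{remark}
By \eqref{class}, both solutions satisfy the conservation laws of mass, momentum and total energy as equalities in the sense of distributions on $\mathbb R^3\times[0,T)$. For $t>0$ the temperature equation holds almost everywhere, and each solution is determined by its state at any earlier positive time. The branching therefore occurs exactly at $t=0$, and it involves no creation of energy and no anomalous dissipation.
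\end{remark}

\begin{remark}
The bound $|\rho_0u_0|\le C/|x|$ is invariant under all the scalings \eqref{scal} of the equations. In this sense Theorem \ref{thm1} is a compressible counterpart of the scenario of \cite{JS}. Since $u$ is bounded, it also shows that Serrin's condition does not imply uniqueness when the density is only in $L^q$ with $q<3$.
\end{remark}

\begin{remark}
Our $\rho_0$ is unbounded, so there is no conflict with \cite{LZ,LT,XZ}. Condition \eqref{coef} consists of Stokes' relation and a large Prandtl number. We do not know whether it can be removed, or whether a similar example exists with bounded density. The solutions are constructed locally in time.
\end{remark}

Let us describe the proof. The gas is arranged in thin, dense, cold shells which accumulate at the origin and are separated by layers of light gas. Layered media of this kind go back to Zababakhin's work on cumulation \cite{Z}. When two shells approach each other, viscosity heats the layer between them, and the layer acts as a spring. At large Reynolds number the shells therefore behave like elastic point masses. We arrange an almost triple collision at every scale. Its outcome depends on the order of its two binary collisions, and this outcome fixes the order at the next larger scale. Both orders reproduce themselves, and there is no smallest scale to choose between them. The idea of a choice inherited from infinitely small scales appears, in other forms, in the sticky particle examples of Bressan and Nguyen \cite{BN} and in \cite{CP}.

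There are two analytical difficulties. First, the shells must remain thin and cold through their collisions. We prove this by localizing the $H^1$ estimate for the effective viscous flux (cf.\ Hoff \cite{H95}) with weights that are affine across each shell. The commutators then see only the pressures in the layers. Second, infinitely many shells have already collided at any positive time, and they must form a regular core. Here we use that, under Stokes' relation, $u=x/t$, $\theta=0$ is an exact solution for an arbitrary density profile. The chain is designed so that the used shells join this expansion, which we show to be stable.

In Section 2 we recall known results and construct the chain and the data. Section 3 contains the \textit{a priori} estimates, and Theorem \ref{thm1} is proved in Section 4.

\section{Preliminaries}

From now on $d\equiv\mathbf1$ and $2\mu+3\lambda=0$. After multiplying $\rho$ and $\theta$ by constants we may assume that $R=2\mu+\lambda=1$. Then $c_v=1/(\gamma-1)$, and \eqref{coef} says that $\kappa$ is small. For all $L,T>0$ the equations are invariant under
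\begin{align}\label{scal}
(\rho,u,\theta)\mapsto\big(L^2T^{-1}\rho,\ TL^{-1}u,\ T^2L^{-2}\theta\big)(Lx,Tt).
\end{align}
We call this passing to the \emph{units} $(L,T)$. The unit of mass is then $LT$.

The first part of the next lemma is from \cite{CK}. The second is \cite[Theorem 1.2]{HL13}, together with the bounds that constitute its proof.

\begin{lemma}\label{l21}
Let $0\le\rho_0\in L^1\cap H^1\cap W^{1,6}$ and $u_0,\theta_0\in D^1_0\cap D^2$, with $\theta_0\ge0$. Assume that, for some $g_1,g_2\in L^2$,
\[
\mu\Delta u_0+(\mu+\lambda)\nabla\divv u_0-\nabla(\rho_0\theta_0)=\sqrt{\rho_0}g_1,\qquad
\kappa\Delta\theta_0+Q(u_0)=\sqrt{\rho_0}g_2 .
\]
Then there is a unique local strong solution. It can be continued as long as $\|\rho\|_{L^\infty_tL^\infty}+\|u\|_{L^2_tL^\infty}$ is finite. Its norms in \eqref{strong} are bounded in terms of this quantity, the length of the interval, the coefficients, and the above norms of the data and of $g_1,g_2$.
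\end{lemma}

Next we pass to Lagrangian coordinates. By uniqueness, spherical symmetry is preserved. Let $r=|x|$, let $u$ also denote the radial velocity, and let $y=\int_0^r\rho s^2ds\in(0,y_\infty)$. Unless stated otherwise, $\partial_t$ is now taken at fixed $y$ and integrals are with respect to $dy$. Put
\[
\eta\triangleq\frac1\rho,\quad b\triangleq\frac ur,\quad D\triangleq\divv u,\quad F\triangleq D-p,\quad S\triangleq F-3b,\quad H\triangleq\kappa r^2\theta_r=\kappa r^4\rho\theta_y .
\]
Since $Q=(D-3b)^2$ and $(ru^2)_y=\eta(2Db-3b^2)$, the equations become
\begin{gather}
r_t=u,\qquad(r^3)_y=3\eta,\qquad\eta_t=(r^3b)_y=\eta F+\theta,\qquad u_t=r^2F_y,\label{lag}\\
\frac{\theta_t}{\gamma-1}=F\eta_t-3(ru^2)_y+H_y=\eta S^2+\theta(S-3b)+H_y.\label{temp}
\end{gather}
If $\bar F=3r^{-3}\int_0^y\eta F$ denotes the average over the ball, and $\bar p$ is defined likewise, then
\begin{align}\label{avg}
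3b=\bar F+\bar p,\qquad S=F-\bar F-\bar p .
\end{align}
The total energy of a strong solution does not increase. Indeed $\Delta\theta\in L^1$, so $H$ has a limit at infinity, and this limit is nonpositive because $0\le\theta\to0$. The regularity \eqref{strong} justifies all the other integrations by parts below, with no terms from $r=0$ or $r=\infty$.

\begin{lemma}\label{l22}
Let $\beta=0$ or $\beta=1/t$, and set $\tF=F-3\beta$, $\tb=b-\beta$. For Lipschitz weights $w(y,t)$ and $W(y)$ that are constant near $y=0$ and $y=y_\infty$,
\begin{align}
\frac12\frac d{dt}\int w\eta\tF^2+\int wr^4F_y^2
&=-\int w_yr^4F_y\tF+(\gamma-1)\int H(w\tF)_y\notag\\
&\quad+\frac12\int(w_t-\beta w)\eta\tF^2+\int w\tF\mathcal N,\label{EF}\\
\frac1{\gamma-1}\frac d{dt}\int W^2\theta^2+\kappa\int W^2r^4\rho\theta_y^2
&\le2\int W^2\theta\big(\eta S^2+\theta(S-3b)\big)+4\kappa\int W_y^2r^4\rho\theta^2,\label{ET}
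\end{align}
where $\mathcal N=(3\gamma-2)\beta\theta+\big[(6\gamma-2)\tb-(\gamma-\frac12)\tF\big](\eta\tF+\theta)-3(3\gamma-1)\eta\tb^2$.
\end{lemma}
{\it Proof.} Differentiating $\eta F=(r^2u)_y-\theta$ in time gives
\[
\eta F_t=\big(r^4F_y-(\gamma-1)H\big)_y-\gamma\eta FD+(3\gamma-1)\eta(2Db-3b^2).
\]
We insert $F=3\beta+\tF$, $b=\beta+\tb$ and $D=3\beta+\tF+p$, use $\beta'=-\beta^2$, and multiply by $w\tF$. This yields \eqref{EF}. For \eqref{ET}, multiply \eqref{temp} by $2W^2\theta$ and use Young's inequality. \hfill$\Box$

\medskip
Next we construct the chain. For small $\alpha>0$ let
\[
\omega=\tfrac35,\qquad\varrho=\omega^{1/\alpha},\qquad\tau=\varrho/\omega,\qquad a=\varrho\tau,\qquad k=\tfrac{\alpha}{2-\alpha},
\]
so that $\omega=a^k$. Consider point masses $\hat m_j$, $j\in\mathbb Z$, on the half-line, with positions $\hat r_j\ge\hat r_{j+1}$ and velocities $\hat u_j$. They move freely and collide elastically. At $t=0$ we prescribe
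\begin{align}\label{chain}
(\hat m,\hat r,\hat u)_{2n}=\big(a^n/19,\ (1+T_*)\varrho^n,\ 0\big),\qquad
(\hat m,\hat r,\hat u)_{2n+1}=\big(a^n,\ \varrho^n,\ \omega^n\big).
\end{align}

\begin{lemma}\label{l23}
If $\alpha$ is small, there is $T_*\in(7,8)$ for which \eqref{chain} admits two motions, labelled $\sigma=0,1$, with $\hat r_{j+2}(t)=\varrho\,\hat r_j(t/\tau)$. In each of them every pair $(j,j+1)$ collides exactly once. The pairs $(0,1)$ and $(1,2)$ do so at distinct times $T_*+O(a)$. The final velocities of the particles $1,2,3$ are, up to $O(a)$,
\begin{align}\label{final}
0.9,\qquad0.66+0.2\sigma,\qquad0.54 .
\end{align}
\end{lemma}
{\it Proof.} Suppose that particle $2$ is set in motion at time $\tau s$ with speed $\omega v$, where $(v,s)$ is near $(1.9,50/7)$. It would reach the undisturbed particle $1$ at time
\[
t^\sharp(v,s)=\frac{1-\varrho(1+T_*)+\varrho vs}{\omega v-1},
\]
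whereas particle $1$ would reach particle $0$ at time $T_*$. If $t^\sharp>T_*$, particle $0$ is launched with speed and time $\mathcal T_0(v,s)=(1.9,T_*)$. If $t^\sharp<T_*$, particle $1$ is first accelerated to $1+\Delta$, where $\Delta=\frac{2a}{19+a}(\omega v-1)$, and particle $0$ is launched with
\[
\mathcal T_1(v,s)=\Big(1.9(1+\Delta),\ T_*-\frac{\Delta}{1+\Delta}(T_*-t^\sharp)\Big).
\]
Define $T_*$ by the linear equation $t^\sharp(1.9,T_*)=T_*+\frac25a$, so that $T_*=\frac{50}7+O(\varrho)$. Then the fixed point of $\mathcal T_0$ satisfies $t^\sharp>T_*$. The map $\mathcal T_1$ has Lipschitz constant $O(a)$, and its fixed point is $v=1.9+\frac7{250}a+O(a^2)$, $s=T_*+O(a)$. Since $\partial_vt^\sharp=-\frac{1500}{49}+O(\varrho)$ and $\partial_st^\sharp=O(\varrho)$, at this point
\[
t^\sharp=T_*+\big(\tfrac25-\tfrac67\big)a+O(a\varrho)<T_* .
\]
Thus each fixed point is consistent with its own order of collisions, and it defines a self-similar motion.

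Up to $O(a)$, particle $2$ has speed $1.14$ and is reflected from a body of speed $0.9$ if $\sigma=0$, and of speed $1$ if $\sigma=1$. This gives \eqref{final}. After any pair has collided, its outer particle is always the faster one, so there are no further collisions. \hfill$\Box$

\medskip
We fix such an $\alpha$, so small that also $k\le\frac1{72}$, $8\tau<1$ and $(1+\alpha)q<3$. The \emph{level} of an index $j\ge0$ is $n=\lfloor j/2\rfloor$, and \emph{the units of $j$} are $(\varrho^n,\tau^n)$. In these units we surround the collision time of $(j,j+1)$ by a small interval in $(7,8)$, called the \emph{window} of $j$. The two windows of a level are taken disjoint and independent of $n$. In the units of $j$,
\begin{align}\label{geo}
C^{-1}(1+t)\le\hat r_{j+1}\le\hat r_j\le C(1+t),\qquad \hat r_j/\hat r_{j+1}\ge1+C^{-1}\ \text{ outside the window of }j.
\end{align}

Three parameters remain, and they are chosen in the order $1\gg\ve\gg\delta\gg\kappa$. Constants $C$ depend only on $\gamma$ and $\alpha$. Constants $M$ may also depend on $\ve$, constants $C_\delta$ on $\ve,\delta$, and constants $C_*$ on $\ve,\delta,\kappa$. We write $o(1)$ for anything bounded by $M\delta^{c'}+C_\delta\kappa^{c'}$ with an absolute $c'>0$. Powers of $|\log\delta|$ can be absorbed into such terms.

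Finally we define the data. For $j\ge0$ let
\[
m_j=\ve^{-2}\hat m_j,\qquad y_j=(1+\delta)\sum_{l\ge j}m_l,\qquad y_j'=y_j-m_j .
\]
The \emph{shells} are $\Sigma_j=[y_j',y_j]$, and the \emph{gaps} are $\Gamma_j=[y_{j+1},y_j']$, of mass $\delta m_j$. The exterior $\Gamma_{-1}=[y_0,y_\infty)$ counts as a gap of level $0$. Take $0\le\psi\in C_c^\infty(0,1)$ with integral one, and put $\psi_j(y)=(\delta m_j)^{-1}\psi\big((y-y_{j+1})/(\delta m_j)\big)$. For $s=0$ or $s=\tau^N$, $N\ge1$, define a state $\mathcal U^\sigma(s)$ of the gas by
\begin{align}\label{data}
r(y_j)=\hat r_j(s),\quad b(y_j)=\frac{\hat u_j(s)}{\hat r_j(s)},\qquad
(\log r)_y=\frac\delta y+\ell_j\psi_j,\quad b_y=\ell_j'\psi_j\quad\text{on }\Gamma_j\cup\Sigma_j .
\end{align}
The constants $\ell_j,\ell_j'$ are fixed by continuity, and \eqref{geo} gives $C^{-1}\le\ell_j\le C$. On $r\ge1+T_*$ we set $u=0$ and continue the density smoothly, independently of $s$ and $\sigma$, so that $\delta r^{-6}\le\rho\le2y_0/\delta$, with $\rho=\delta r^{-6}$ for $r\ge1+T_*+\delta^2$. The temperature is $\theta=\kappa y(y_\infty-y)$. Note that \emph{$\mathcal U^\sigma(0)$ does not depend on $\sigma$}.

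Let $f=\delta+y\sum\psi_j$ for $y\le y_0$. On $\Gamma_{-1}$ let $f$ be the value of $y\eta/r^3$ in the above states. Set $\hat f=\min\{f,1/\delta\}$. Along a solution we measure deformation by
\begin{align}\label{J}
J\triangleq\frac{y\eta}{fr^3}=\frac{y(\log r)_y}f,\qquad J_t=SJ+\frac{y\theta}{fr^3}.
\end{align}
In the states \eqref{data} we have $C^{-1}\le J\le C$, and $|F|\le C$ on $\Gamma_j\cup\Sigma_j$ in the units of $j$.

\section{A priori estimates}

Put $c_0=\min\{1,\gamma-1\}$ and $c=c_0/(2\gamma)$. Choose $K=\tau^{-n_0}$, $n_0\in\mathbb N$, such that
\[
\vt\triangleq\ve K\in[\ve^{c/10},\tau^{-1}\ve^{c/10}].
\]
Fix $\sigma$ and $N$. We start at time $t_N=\tau^N$ from $\mathcal U^\sigma(t_N)$, modified by taking $b(y_j)=1/t_N$ for $j>2(N+n_0)$. Near the origin these data satisfy $u=x/t_N$, $\rho\le C_*r^{1/k-3}$ and $r|\nabla\rho|+|\nabla^2\theta|\le C_*\rho$, with constants that may here depend on $N$. Hence Lemma \ref{l21} applies. Let the solution exist on $[t_N,\bar t\,]$ with $\bar t\le1$. All time intervals below are intersected with this one, and no constant below depends on $N$ or $\bar t$.

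A gap of level $n$ is \emph{active} while $t\le K\tau^n$. Let $\Omega_j=\Sigma_{j+1}\cup\Gamma_j\cup\Sigma_j$, with $\Sigma_{-1}=\emptyset$. Let $w_j$ be the continuous function supported in $\Omega_j$ which equals $1$ on $\Gamma_j$ and is affine on each shell. Then $\sum w_j=1$. For $j\ge0$ denote
\[
r_j\triangleq\frac1{m_j}\int_{\Sigma_j}r,\quad u_j\triangleq r_j',\quad V_j\triangleq\frac{r_j^3-r_{j+1}^3}3,\quad P_j\triangleq\int w_j\theta,\quad\Pi_j\triangleq\frac{P_j-V_j'}{V_j},
\]
and set $\Pi_{-1}=0$.

The $i$-th \emph{stage} is $I_i=[K\tau^i,K\tau^{i-1}]$, where $i$ decreases from $N+n_0$ to $n_0+1$. During $I_i$ the active gaps are those with $j\le2i-1$, and the \emph{core} is $\mathcal C_i=(0,y_{2i}']$. On $I_i$ we redefine $\Pi_{2i}\triangleq-F(y'_{2i},t)$. The \emph{core units} are $(K\varrho^i,K\tau^i)$. In them $t\in[1,1/\tau]$, and $y_{2i}'$ is comparable to $\vt^{-2}$. Put $\xi=y/y_{2i}'$ and
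\[
g(t)\triangleq\sup_{\mathcal C_i}\big(|F-3/t|+|b-1/t|+\xi^{-1/4}|S|\big).
\]
With $T_1=8/\tau^2$, we consider the following assumptions.

\smallskip
\noindent(H1) For $j\ge0$, in the units of $j$: while $\Gamma_{j-1}$ is active,
\[
|r_j-\hat r_j|\le\vt^4(1+t),\qquad|u_j|\le3,\qquad|u_j-\hat u_j|\le\vt^4\ \text{ if }t\ge T_1;
\]
and while $\Gamma_j$ is active, $\ve^2P_j\le\gamma$ and $V_j^{-1}\le\exp(\ve^{-3})$.

\smallskip
\noindent(H2) For $j\ge-1$, in the units of $j$ and over the time when $\Gamma_j$ is active,
\[
\sup_t\Big(\int_{\Omega_j}\big(\eta F^2+J^2+\hat f^{-2}\theta^2\big)+\sup_{\Omega_j}J^{-1}\Big)+\iint_{\Omega_j}r^4F_y^2\le|\log\delta|,\qquad\iint_{\Omega_j}r^{-4}H^2\le\delta .
\]
Moreover $(r/r|_{t=t_N})^{\pm1}\le|\log\delta|$ on $\Gamma_{-1}$.

\smallskip
\noindent(H3) In every stage, in core units, $\|g\|_{L^2(I_i)}\le\vt^{11/4}$.

\subsection{Lower-order estimates}

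\begin{proposition}\label{p1}
Let $\ve$, then $\delta$, and then $\kappa$ be sufficiently small. If {\rm(H1)--(H3)} hold on $[t_N,\bar t\,]$, then they hold with all right-hand sides multiplied by $9/10$.
\end{proposition}

We assume (H1)--(H3) in Lemmas \ref{l31}--\ref{l34}. For functions on a gap, $o(1)$ is meant in $L^2_tL^\infty_y$. In differential equations and inequalities it is meant in $L^1_t$. We first reduce the active cells to ordinary differential equations.

\begin{lemma}\label{l31}
Let $\Gamma_j$ be active, and use the units of $j$. On each shell $\Sigma_l\subset\Omega_j$, uniformly in time,
\begin{align}\label{thin}
\int_{\Sigma_l}(\eta+\theta+\eta|F|)+\sup_{\Sigma_l}\big(|r-r_l|+|u-u_l|\big)=o(1),
\end{align}
and
\begin{align}\label{ode1}
m_lu_l'=r_l^2(\Pi_l-\Pi_{l-1})+o(1).
\end{align}
On $\Gamma_j$ we have $r^3|b|\le M+o(1)$ and
\begin{align}\label{gap}
F=-\Pi_j+o(1)\quad(j\ge0),\qquad r^{7/2}F=o(1)\quad(j=-1).
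\end{align}
For $j\ge0$,
\begin{align}\label{ode2}
\frac{P_j'}{\gamma-1}=-\Pi_jV_j'-3(r_ju_j^2-r_{j+1}u_{j+1}^2)+o(1)
=-\frac{P_jV_j'}{V_j}+\frac{r_j^3r_{j+1}^3}{V_j}\Big(\frac{u_j}{r_j}-\frac{u_{j+1}}{r_{j+1}}\Big)^2+o(1).
\end{align}
Finally, if $j\ge0$ and $|\tF|+|\tb|\le A+o(1)$ on $\Gamma_j$, with $A,\beta\le M$, then
\begin{align}\label{non}
\int_{\Omega_j}|\tF\mathcal N|\le CA\big(A^2V_j+(A+\beta)P_j\big)+o(1)\quad\text{in }L^1_t.
\end{align}
For $j=-1$ and $\beta=0$ this integral is $o(1)$.
\end{lemma}
{\it Proof.} 1. By (H1) and \eqref{geo}, the length of the time interval and the quantities $r_l^{\pm1}$, $|u_l|$, $P_j$, $V_j^{-1}$ are at most $M$. Also $\int_{\Gamma_{-1}}\theta\le M$, by the energy inequality. On a shell $f=\delta$, so (H2) shows that $\int(\log r)_y=\delta\int J/y$ and $\int\theta$ are $o(1)$. Hence so are $\int\eta$ and $\int\eta|F|\le(\int\eta)^{1/2}(\int\eta F^2)^{1/2}$. Since $(r^2u)_y=\eta F+\theta$, we obtain \eqref{thin}.

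2. For $j\ge0$, the oscillation of $F$ on $\Gamma_j$ is at most $M\delta^{1/2}\|r^2F_y\|_{L^2(\Gamma_j)}=o(1)$. By \eqref{lag} and \eqref{thin},
\[
\int_{\Gamma_j}\eta=V_j+o(1),\qquad\int_{\Gamma_j}\eta F=V_j'-P_j+o(1).
\]
In the exterior, $F$ vanishes at infinity and $y_\infty-y\le M\delta|\log\delta|^3r^{-3}$, while $|F|\le r^{-2}(y_\infty-y)^{1/2}\|r^2F_y\|_{L^2(\Gamma_{-1})}$. This proves \eqref{gap}. Integrating $(r^3b)_y=\eta F+\theta$ gives the bound on $r^3b$. With Hardy's inequality it also gives
\begin{align}\label{crude}
\sup_t\int_{\Omega_j}\eta(F^2+b^2)+\|F\|^2_{L^2_tL^\infty(\Omega_j)}\le M|\log\delta| .
\end{align}

3. Integrating $u_t=r^2F_y$ over $\Sigma_l$ and replacing $r$ by $r_l$ yields \eqref{ode1}. Next we test the first form of \eqref{temp} with $w_j$. By \eqref{thin}, \eqref{gap} and \eqref{crude},
\[
\int w_jF\eta_t=-\Pi_jV_j'+o(1),\qquad\int w_j(ru^2)_y=r_ju_j^2-r_{j+1}u_{j+1}^2+o(1),
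\]
and $\int w_{j,y}H=o(1)$ by (H2). This is the first equality in \eqref{ode2}, and the second is algebra.

Lastly, $|\tF\mathcal N|\le C|\tF|\big[\eta(\tF^2+\tb^2)+\theta(\beta+|\tF|+|\tb|)\big]$. The shells contribute $o(1)$, by \eqref{thin} and \eqref{crude}. On the gap we bound the first factor by $A+o(1)$, or by $o(1)$ if $j=-1$, and use \eqref{crude} for the term containing $o(1)$. This gives \eqref{non}. \hfill$\Box$

\begin{lemma}\label{l32}
The improved form of {\rm(H1)} holds. Moreover, during $I_i$ and in core units,
\begin{align}\label{hubble}
P_j\le C\vt^8,\qquad\Big|\Pi_j+\frac3t\Big|+\Big|\frac{u_{j+1}}{r_{j+1}}-\frac1t\Big|\le C\vt^4,\qquad 2i-3\le j\le2i-1 .
\end{align}
\end{lemma}
{\it Proof.} 1. We claim that, in the units of $j$,
\begin{align}\label{entropy}
\ve^2P_jV_j^{\gamma-1}\le C\ve^{c_0}\qquad(t\le T_1).
\end{align}
The left-hand side is initially $o(1)$. It is at most $\gamma\ve^{\gamma-1}$ when $V_j\le\ve$. When $V_j\ge\ve$, its derivative is at most $C\ve^2V_j^{\gamma-2}+o(1)\le C\ve+o(1)$, by \eqref{ode2}. This proves the claim.

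Outside the window of $j$, (H1) and \eqref{geo} give $V_j\ge C^{-1}$, and so $\ve^2(P_j+|\Pi_j|)\le C\ve^{c_0}$. By \eqref{ode1}, at such times $t\le T_1$ the gap $\Gamma_j$ changes the velocities of its shells by only $O(\ve^{c_0})$.

2. Consider the window of $j$. Write $e=\ve^2P_j$, $\pi=\ve^2\Pi_j$, $V=V_j$ and $h=r_j-r_{j+1}$, so that $h$ is comparable to $V$. Suppose that $h'=-v_0$ at the beginning of the window, with $v_0\in[0.1,1.1]$. The neighbouring gaps are outside their windows. Hence, up to errors $O(\ve^{c_0})$ in $L^1_t$,
\begin{align}\label{two}
\hat m_ju_j'=r_j^2\pi,\qquad\hat m_{j+1}u_{j+1}'=-r_{j+1}^2\pi,\qquad e'=-(\gamma-1)\pi V',
\end{align}
while $\pi=e/V-\ve^2(\log V)'$ exactly. Dividing the first equation by $r_j^2$ and integrating by parts, we find $|\int\pi\,dt|\le C$. It follows that
\[
V\ge\exp(-C\ve^{-2}),\qquad\int\frac eV\,dt\le C,\qquad
\int e\,dt=\int\Big(\frac eV\Big)^{1-\frac1\gamma}(eV^{\gamma-1})^{\frac1\gamma}dt\le C\ve^{c_0/\gamma}.
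\]
Since $|(r_j^2-r_{j+1}^2)\pi|\le C(e+\ve^2)$, the momentum $\hat m_ju_j+\hat m_{j+1}u_{j+1}$ is constant up to $O(\ve^c)$. By \eqref{two}, so is the sum of the kinetic energy and $e/(\gamma-1)$. Therefore
\begin{align}\label{rel}
h'^2+C_1e=v_0^2+O(\ve^c),\qquad C_1=\frac2{\gamma-1}\Big(\frac1{\hat m_j}+\frac1{\hat m_{j+1}}\Big).
\end{align}
When $h\ge\ve^c$, \eqref{entropy} gives $e\le C\ve^c$, so that $|h'|=v_0+O(\ve^c)$. Further, $h\pi\ge-C\ve^2$, whence $(hh')'\ge v_0^2-C_1e$ up to $O(\ve^c)$ in $L^1_t$. An interval on which $h\le\ve^c$ thus has length $O(\ve^c)$.

So $h$ decreases at speed $v_0+O(\ve^c)$, stays below $\ve^c$ for a time $O(\ve^c)$, and then increases at speed $v_0+O(\ve^c)$. In other words, the positions, and the velocities at the end of the window, are those of an elastic collision up to $O(\ve^c)$. By \eqref{rel}, $e\le\gamma/2$, and each velocity stays within $O(\ve^c)$ of the interval between its incoming and outgoing values.

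3. In the units of level $n$, let $(v_n,s_n)$ be defined by $u_{2n}=v_n$ and $r_{2n}=1+T_*+v_n(t-s_n)$ at $t=8$. For $n=N+1$ use the initial time instead. Let $E_n$ be the distance from $(v_n,s_n)$ to the fixed point of $\mathcal T_\sigma$, so that $E_{N+1}=o(1)$. If $E_{n+1}$ is small, Steps 1 and 2 apply successively to the two windows of level $n$. They give
\[
(v_n,s_n)=\mathcal T_\sigma(v_{n+1},s_{n+1})+O(\ve^c).
\]
Hence $E_n\le\frac12E_{n+1}+C\ve^c$, and $E_n\le C\ve^c$ for every $n$ reached before $\bar t$. Consequently, for $t\le T_1$ in the units of $j$, we have $|r_j-\hat r_j|\le C\ve^c$ and $|u_j|\le2$. Outside the windows of $j$ and $j-1$ we also have $|u_j-\hat u_j|\le C\ve^c$. Recall that $\ve^c\le\vt^{10}$.

4. Let $T_1\le t\le K/\tau$. Since $\bar t\le1$, this concerns only levels $n\ge3$. The shells $j-1$, $j$ and $j+1$ have had their last collisions, so for them $\hat r=\hat ut+O(1)$. By (H1) and Step 3,
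\[
V_j\ge C^{-1}t^3,\qquad V_j'\ge0,\qquad|u_l/r_l-1/t|\le C(t^{-2}+\vt^4t^{-1}),
\]
as long as the gap and shells in question belong to active cells. Then \eqref{ode2} gives $P_j'\le C(t^{-1}+\vt^8t)+o(1)$. Since $\ve K=\vt$, we obtain
\[
\ve^2P_j\le C\vt^{10},\qquad|\Pi_j+3/t|\le C\big(\ve^{-2}\vt^{10}t^{-3}+t^{-2}+\vt^4t^{-1}\big),
\]
and likewise for $\Gamma_{j-1}$. These bounds imply \eqref{hubble}. In \eqref{ode1} the terms $3/t$ cancel, so the active gaps change $u_j$ by at most
\[
C\int_{T_1}^{K/\tau}\big(\vt^{10}t^{-1}+\ve^2+\ve^2\vt^4t\big)dt\le C\vt^6 .
\]
During $I_i$ the core changes $u_{2i}$ by at most $C\vt^2\|g\|_{L^1}\le C\vt^{19/4}$. Thus $|u_j-\hat u_j|\le C\vt^{19/4}$, and integration gives the bound on $r_j-\hat r_j$. \hfill$\Box$

\medskip
We now show that the core follows the expansion $u=x/t$.

\begin{lemma}\label{l33}
In every stage, in core units, $\|g\|_{L^2(I_i)}\le C\vt^3$. With $\phi=\sum_{j\ge2i}w_j$ and $\beta=1/t$,
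\begin{gather}
C^{-1}\xi^{2k}\le r\le C,\qquad\rho\le C_\delta\xi^{1-4k}\qquad\text{on }\mathcal C_i,\label{c1}\\
\sup_t\int\phi^2\theta^2+\kappa\iint\phi^2r^4\rho\theta_y^2\le C_\delta,\label{c2}\\
\sup_t\int\phi\eta\tF^2+\iint\phi r^4F_y^2\le C\vt^8.\label{c3}
\end{gather}
\end{lemma}
{\it Proof.} 1. A particle with $a^{n-i+1}<\xi\le a^{n-i}$ entered the core at the beginning of $I_n$, or was there at time $t_N$. By (H1) and (H2), or by \eqref{data}, it then satisfied, in the present units,
\[
C^{-1}\omega^{n-i}\le r/t\le C\omega^{n-i},\qquad\eta/t^3\ge C_\delta^{-1}(\omega^3/a)^{n-i}.
\]
We have $(\log(r/t))_t=\tb$ and $(\log(\eta/t^3))_t\ge\tF$. By (H3), these bounds deteriorate by at most a factor $e^{C\vt}\le a^{-k}$ per stage. Since $\omega=a^k$, \eqref{c1} follows.

In each of the next three steps a functional grows by at most a factor $2$ during a stage, up to an additive term. Passing to the next core units multiplies it by at most $1/4$, up to the contribution of the entering cells. It is therefore bounded, uniformly in $i$, by a multiple of its initial value and of these additive terms.

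2. Let $Z_1^2=\int\phi^2\theta^2$ and $Z_2^2=\int_{\mathcal C_i}\xi\eta^2t^{-6}$. We use \eqref{ET} with $W=\phi$ and discard the negative term coming from $-3/t$. The shell $\Sigma_{2i}$ contributes $o(1)$, by (H2) and \eqref{crude}. Since $S^2\le g^2\xi^{1/2}$ on the core,
\[
(Z_1^2)'+(\gamma-1)\kappa\int\phi^2r^4\rho\theta_y^2\le CgZ_1^2+Cg^2Z_1Z_2+o(1),\qquad Z_2'\le gZ_2+Z_1 .
\]
So $Z=Z_1^2+\vt^2Z_2^2$ obeys $Z'\le C(g+\vt^{-1}g^2+\vt)Z+o(1)$. The change of units multiplies $y$ and $\xi$ by $a$, $\theta$ by $\omega^2$, and $\eta/t^3$ by $\omega^3/a$. It therefore multiplies $Z_1^2$ by $a\omega^4$ and $Z_2^2$ by $\omega^6$. The entering cells add at most $C_\delta$, by (H2). Initially $Z\le C_\delta\int_0^1\xi^{6k-1}d\xi$. This proves \eqref{c2}. With \eqref{c1} it gives
\begin{align}\label{flux}
\iint_{\mathcal C_i}r^{-4}H^2\le C_\delta\kappa .
\end{align}

3. By \eqref{c2}, $\int_0^y\theta\le C_\delta\xi^{1/2}$. Choose $\xi_0\in(0,1)$, depending on $\ve$ and $\delta$, such that this is at most $\vt^6\xi^{1/3}$ for $\xi\le\xi_0$. Let $W=\max\{\xi,\xi_0\}^{-1/3}$ on $\mathcal C_i$ and $W=\phi$ elsewhere, and put $\Theta=\int W\theta$. From \eqref{temp}, \eqref{thin}, (H2) and \eqref{flux},
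\[
\Theta'\le Cg\Theta+Cg^2\int_{\mathcal C_i}\xi^{1/6}\eta+o(1)\le Cg\Theta+Cg^2+o(1).
\]
The change of units and weight multiplies $\Theta$ by at most $a^{2/3}\omega^2$. The entering cells add at most $C\vt^8$, by \eqref{hubble}, and initially $\Theta=o(1)$. Thus $\Theta\le C\vt^{11/2}$. Since $k\le1/72$, on the whole core
\begin{align}\label{pbar}
\int_0^y\theta\le C\vt^{11/2}\xi^{1/3},\qquad\bar p\le C\vt^{11/2}\xi^{1/3-6k}\le C\vt^{11/2}\xi^{1/4}.
\end{align}

4. We apply \eqref{EF} with $\beta=1/t$ and $w=\phi+\zeta(t)(w_{2i-1}+w_{2i-2})$, where $\zeta$ increases linearly from $0$ to $1$ over the full stage. The weight at the end of one stage is then the weight at the beginning of the next. Set $X=\int w\eta\tF^2$ and $Y=\int wr^4F_y^2$.

On the core, \eqref{avg}, \eqref{pbar} and Hardy's inequality give $\int_{\mathcal C_i}\eta\tb^2\le CX+C\vt^{11}$. Hence
\[
\int_{\mathcal C_i}|\tF\mathcal N|\le CgX+C(g+g^2)\vt^{11/2}.
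\]
On $\Gamma_j$ with $2i-3\le j\le2i-1$, \eqref{gap}, \eqref{hubble} and the identity $(r^3\tb)_y=\eta\tF+\theta$ show that $|\tF|+|\tb|\le C\vt^4+o(1)$. By \eqref{thin} and \eqref{non}, the term with $w_t$ and the rest of the term with $\mathcal N$ are therefore at most $C\vt^8+o(1)$.

The derivative $w_y$ is supported in three shells and is constant on each of them. By \eqref{thin} and (H2),
\begin{align}\label{edge}
-\int_{\Sigma_l}w_yr^4F_y\tF=-\frac12w_yr_l^4\big(\tF(y_l)^2-\tF(y_l')^2\big)+o(1).
\end{align}
Here $-C\vt^2\le w_y\le0$, so only the outer value, which lies in one of the three gaps above, contributes positively. Thus \eqref{edge} is at most $C\vt^{10}+o(1)$. The term with $H$ is at most $\frac12Y+o(1)$, by (H2) and \eqref{flux}. Altogether,
\[
X'+Y\le CgX+C(g+g^2)\vt^{11/2}+C\vt^8+o(1).
\]
The additive terms integrate to at most $C\vt^8$, because $\frac{11}4+\frac{11}2>8$. The change of units multiplies $X$ by $\omega^3\tau$, and initially $X\le CK^{-2}+o(1)\le\vt^8$. This proves \eqref{c3}.

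5. By \eqref{c1}, the oscillation of $F$ on $(0,y)\subset\mathcal C_i$ is at most
\[
\Big(\int_0^yr^{-4}\Big)^{1/2}Y^{1/2}\le C\vt^{-1}\xi^{1/2-4k}Y^{1/2}.
\]
The core has volume at least $C^{-1}$. Hence \eqref{avg} and \eqref{pbar} yield $g\le C(X^{1/2}+\vt^{-1}Y^{1/2}+\vt^{11/2})$, and so $\|g\|_{L^2(I_i)}\le C\vt^3$. \hfill$\Box$

\begin{lemma}\label{l34}
{\rm(H2)} holds with $M$ in place of $|\log\delta|$, and with $C_\delta\kappa$ in place of the bound $\delta$.
\end{lemma}
{\it Proof.} 1. Apply \eqref{EF} with $\beta=0$ and $w=w_j$. The term with $H$ is $o(1)$, and the term with $\mathcal N$ is at most $M$ in $L^1_t$ by \eqref{non}. As in \eqref{edge}, the term with $w_y$ involves, up to $o(1)$, only values of $F$ in $\Gamma_{j-1}$, $\Gamma_j$ and $\Gamma_{j+1}$. These are bounded by $M$ in $L^2_t$, by \eqref{gap}, or by (H3) if $\Gamma_{j+1}$ is in the core. Hence
\[
\sup_t\int w_j\eta F^2+\iint w_jr^4F_y^2\le M .
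\]
Adding the estimates for $j\pm1$, or \eqref{c3} when $\Gamma_{j+1}$ is in the core, we obtain the same bound on $\Omega_j$ without the weight. Let $\Omega_j^+=\Gamma_{j+1}\cup\Omega_j\cup\Gamma_{j-1}$, with $\Gamma_{-2}=\emptyset$. By Lemma \ref{l31} and (H3), the function
\[
g_j(t)\triangleq\sup_{\Omega_j^+}r^3(|S|+|b|)
\]
is then bounded by $M$ in $L^2_t$. From \eqref{J} and $(\log r)_t=b$ we get $J^{-1}\le M$ on $\Omega_j^+$, and $(r/r|_{t=t_N})^{\pm1}\le M$ on $\Gamma_{-1}$. In particular $f\le Mr^3\hat f$ on $\Omega_j^+$.

2. Let $\chi(y)$ be a smooth cutoff which equals $1$ on $\Omega_j$ and is supported in $\Omega^+_j$. We use \eqref{ET} with $W=\chi/\hat f$. On the support of $W_y$, the quantities $|W_y|$, $r$, $\rho$ and $\int\theta^2$ are at most $C_\delta$, by (H2) and Lemma \ref{l33}. Also
\[
W\eta S^2\le Mg_j^2\chi J,\qquad\chi\,\frac{y\theta}{fr^3}\le MW\theta .
\]
Together with \eqref{J}, this shows that $Z=\int(W^2\theta^2+\chi^2J^2)$ satisfies
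\[
Z'+(\gamma-1)\kappa\int W^2r^4\rho\theta_y^2\le M(1+g_j^2)Z+C_\delta\kappa .
\]
Initially $Z\le M$, so Gronwall's inequality gives $Z\le M$. It also gives $\iint_{\Omega_j}r^{-4}H^2=\kappa^2\iint_{\Omega_j}r^4\rho^2\theta_y^2\le C_\delta\kappa$. \hfill$\Box$

\medskip
\noindent\textbf{Proof of Proposition \ref{p1}.} Choose $\ve$ so small that Lemmas \ref{l32} and \ref{l33} improve (H1) and (H3). Next choose $\delta$ so small that $M\le\frac12|\log\delta|$ and that the terms $M\delta^{c'}$ are below all the powers of $\ve$ used above. The remaining requirements hold for every sufficiently small $\kappa$, and Lemma \ref{l34} then improves (H2). \hfill$\Box$

\subsection{Higher-order estimates}

From now on constants may depend on $\kappa$. In this subsection Lebesgue norms are Eulerian.

\begin{lemma}\label{l35}
Assume {\rm(H1)--(H3)}. On each $\Omega_j$ while $\Gamma_j$ is active, and on each $\mathcal C_i$ during $I_i$, we have in the corresponding units
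\begin{align}\label{high}
\sup_t\big(\|(\sqrt\rho\dot u,\nabla\theta)\|_{L^2}+\|\nabla u\|_{L^2\cap L^6}+\|u\|_{L^\infty}\big)
+\int\Big(\|(\sqrt\rho\dot\theta,\Delta\theta)\|_{L^2}^2+\|r^{\frac12}(\dot u,\theta_r)\|^2_{L^\infty}\Big)dt\le C_* .
\end{align}
Moreover, $|y(\log\eta)_y|\le C_*$ for $y\le y_0$, and $|(\log\eta)_y|\le C_*r^3$ on $\Gamma_{-1}$.
\end{lemma}
{\it Proof.} 1. Let $\chi(y)$ be a smooth cutoff which equals $1$ on the set in question and is supported in $\Omega_j^+$ or in $\mathcal C_i\cup\Omega_{2i-1}$, respectively. On its support we already control $\rho$ in $L^\infty$, $\sqrt\rho\theta$ in $L^\infty_tL^2$, $(\sqrt\rho\dot u,\nabla\theta)$ in $L^2_tL^2$, and $(F,b)$ in $L^\infty_tL^2\cap L^2_tL^\infty$. By the radial Sobolev inequality, $r^{1/2}\theta$ is bounded in $L^2_tL^\infty$. So is $p$, by \eqref{c1}. Hence $\nabla u$ is bounded in $L^\infty_tL^2\cap L^2_tL^\infty$. Finally, $\eta_t=\eta F+\theta$ shows that $\rho\ge C_*^{-1}$ on the support of $\nabla\chi$.

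We now localize two standard estimates (see \cite{H95,HL13}), noting that $\dot\chi=0$. Apply $\partial_t+\divv(u\,\cdot)$ to the Eulerian momentum equation and test with $\chi^4\dot u$. Test the temperature equation with $\chi^4\dot\theta$ and use $|\dot Q|\le C|\nabla u|(|\nabla\dot u|+|\nabla u|^2)$. For any $\nu\in(0,1)$ this gives
\begin{align*}
\frac d{dt}\|\chi^2\sqrt\rho\dot u\|_{L^2}^2+\mu\|\chi^2\nabla\dot u\|_{L^2}^2&\le C_*\|\chi^2\sqrt\rho\dot\theta\|_{L^2}^2+C_*G,\\
\frac d{dt}\int\chi^4(\kappa|\nabla\theta|^2-2Q\theta)dx+c_v\|\chi^2\sqrt\rho\dot\theta\|_{L^2}^2&\le\nu\|\chi^2\nabla\dot u\|_{L^2}^2+C_*\nu^{-1}G,
\end{align*}
where, with norms taken over the support of $\chi$,
\[
G=(1+\|\nabla u\|_{L^\infty}^2)(1+\|\chi^2\nabla\theta\|_{L^2}^2)+\|(\sqrt\rho\dot u,\nabla\theta)\|_{L^2}^2 .
\]
Here we used $\|\chi^2\theta\nabla u\|_{L^2}\le\|\chi^2\theta\|_{L^6}\|\nabla u\|_{L^3}$.

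Put $B=1+\|\chi^2(\sqrt\rho\dot u,\nabla\theta)\|_{L^2}$. Since $\nabla F=\rho\dot u$, we have $\|\chi^2(\nabla u,\theta)\|_{L^6}\le C_*B$, and so $\int\chi^4Q\theta\,dx\le C_*B^{3/2}$. We add a large multiple of the second inequality to the first, take $\nu$ small, and apply Gronwall's inequality. For $\Omega_j$ and for the first stage we start at $t_N$, where $B\le C_*$. For a later stage we start at a time in the preceding stage at which $B\le C_*$. Such a time exists because $B$ is bounded in $L^2_t$. The temperature equation and the radial Sobolev inequality then give the remaining terms of \eqref{high}.

2. By \eqref{lag}, the function $z=(\log\eta)_y$ satisfies
\[
z_t+pz=r^{-2}(\dot u+\theta_r),\qquad p\ge0 .
\]
The quantity $|yz|$ is invariant under scaling, and it initially obeys the asserted bounds. By \eqref{high}, it increases by at most $C_*$ while the particle is in an active cell. During a stage spent in the core it increases by at most $C_*\xi^{1-5k}$, by \eqref{c1}. Since $\xi$ is multiplied by $a$ at each new stage, these increments are summable. \hfill$\Box$

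\section{Proof of Theorem \ref{thm1}}

Fix $\ve$ and $\delta$ as in Proposition \ref{p1}, and let $\kappa$ be any sufficiently small positive number.

\textbf{Step 1. The approximate solutions.} Only finitely many cells and stages occur for a given $N$. The flow of a strong solution is bi-Lipschitz and its temperature is bounded, so the argument in Step 5 of Lemma \ref{l33} shows that $g$ is square integrable in time. Thus the quantities in (H1)--(H3) depend continuously on $\bar t$, and the inequalities are strict for $\bar t$ near $t_N$. By Proposition \ref{p1}, they persist as long as the solution exists and $\bar t\le1$. They bound $\rho$ and $u$ in $L^\infty$. By Lemma \ref{l21}, the solution exists on $[t_N,1]$ and satisfies all the estimates of Section 3 there.

\textbf{Step 2. Bounds independent of $N$.} We return to the original units and sum over cells and stages. At level $n$, the unit of $u$ is $\omega^n$. The unit of $\|\nabla u\|^2_{L^2}$ and of $\|\sqrt\rho\dot u\|^2_{L^2_tL^2}$ is $(\omega^3\tau)^n$. The unit of $\|\sqrt\rho\theta\|_{L^2}^2$ and of $\|\nabla\theta\|^2_{L^2_tL^2}$ is $(a\omega^4)^n$. Hence
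\begin{align}\label{unif}
\sup_{[t_N,1]}\big(\|u\|_{L^\infty}+\|(\nabla u,\sqrt\rho\theta)\|_{L^2}\big)+\int_{t_N}^1\|(\sqrt\rho\dot u,\nabla\theta)\|_{L^2}^2dt\le C_* .
\end{align}
A particle of level $n$ has density at most $C_*(a/\varrho^3)^n=C_*\varrho^{-(1+\alpha)n}$ while it is in an active cell. This bound persists in the core, where $(\log\eta)_t\ge3/t-g$. Therefore $\rho$ is bounded in $L^\infty_tL^{q'}$ whenever $q'\ge1$ and $(1+\alpha)q'<3$, and in particular for some $q'>q$.

Fix $t_*>0$. The interval $[t_*/2,1]$ meets a number of stages and active cells that is independent of $N$. We have $|\nabla\rho|=\rho^2r^2|(\log\eta)_y|$, and $\rho\le C_*r^{-6}$ on $\Gamma_{-1}$. So Lemma \ref{l35} and \eqref{c1} bound $\rho$ in $H^1\cap W^{1,\infty}$ on this interval. By \eqref{high} and elliptic regularity, there is a time in $[t_*/2,t_*]$ at which the solution satisfies the hypotheses of Lemma \ref{l21} with norms independent of $N$. Here $g_1=\sqrt\rho\dot u$ and $g_2=\sqrt\rho(c_v\dot\theta+\theta D)$. By that lemma, the norms in \eqref{strong} are bounded on $[t_*,1]$ uniformly in $N$.

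\textbf{Step 3. The limit.} By the Aubin--Lions lemma and a diagonal argument, a subsequence converges locally uniformly on $\mathbb R^3\times(0,1]$ to a solution $(\rho^\sigma,u^\sigma,\theta^\sigma)$ with the same bounds. Its continuity in time follows as in \cite{CK}, so it is strong on every $[t_*,1]$. The maps $r(y,t)$ converge as well.

A compact set of labels $y\in(0,y_\infty)$ lies in finitely many cells, which are all active for small $t$. On such a set, $u_t$ and $\theta_t$ are bounded in $L^2_tL^2_y$ by \eqref{high}, and $\eta_t$ and $r_t$ are bounded in $L^2_tL^\infty_y$. Hence these functions are uniformly H\"older continuous in time down to $t_N$. Their values at $t_N$ converge to those of $\mathcal U^\sigma(0)$. Let $(\rho_0,u_0,\theta_0)$ denote this state, which does not depend on $\sigma$. Then, as $t\downarrow0$, $\rho^\sigma\to\rho_0$ locally uniformly and $(u^\sigma,\theta^\sigma)\to(u_0,\theta_0)$ in $L^2_{loc}$ on $\mathbb R^3\setminus\{0\}$. The total mass is constant, so $\rho^\sigma\to\rho_0$ in $L^1$, and by interpolation in $L^q$. With \eqref{unif}, we obtain \eqref{class}. This proves (ii).

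\textbf{Step 4. The two solutions differ.} Let $n\ge1$ and $t=8\tau^n$. By Lemma \ref{l23}, the positions of particle $2n+2$ in the two motions differ at this time by $\big(0.2(8-T_*)+O(a)\big)\varrho^n\ge\varrho^n/10$. By (H1), which passes to the limit, the mean radius of $\Sigma_{2n+2}$ is within $C\vt^4\varrho^n$ of that position. Hence the maps $r(\cdot,t)$ of the two solutions differ. They are determined by the densities through $y=\int_0^r\rho s^2ds$, so $\rho^0(\cdot,t)\ne\rho^1(\cdot,t)$. This proves (iii).

\textbf{Step 5. Smallness of the data.} By \eqref{data}, the data are smooth away from the origin, $u_0$ has compact support, and near the origin
\[
\rho_0\le C_*|x|^{-1-\alpha},\qquad|u_0|+|x||\nabla u_0|\le C_*|x|^\alpha,\qquad\theta_0\le C_*|x|^{2-\alpha}.
\]
Thus all the quantities in (i) are finite. Apply \eqref{scal} with $T=L^{1-s}$, where $0<s<\min\{1,3/q-1\}$. For $1\le q'\le q$, the norm $\|\rho_0\|_{L^{q'}}$ is multiplied by $L^{1+s-3/q'}$. The quantities $\|u_0\|_{L^\infty}$, $\|\theta_0\|_{L^\infty}$, $\|\nabla u_0\|_{L^2}$ and $\mathbb E_0$ are multiplied by $L^{-s}$, $L^{-2s}$, $L^{-s-1/2}$ and $L^{-s-2}$, respectively. Taking $L$ large gives \eqref{small} and completes the proof of Theorem \ref{thm1}. \hfill$\Box$

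\end{document}
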